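\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{propo}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb F}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lam}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\vp}{\varphi}

\begin{document}

\title[Class numbers of linear groups]{The maximal number of conjugacy classes\\ of a finite linear group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Conjugacy classes, finite linear groups, $p$-groups, unipotent radicals}

\begin{abstract}
We study the number of conjugacy classes of an arbitrary subgroup of $GL_n(q)$, where $q$ is a power of a prime $p$. We prove that this number is $O(q^{\lfloor n^2/4\rfloor+1})$, which is best possible. For $p$-subgroups we find the exact maximum for all $n$ and $q$. It is attained only by unipotent radicals of parabolic subgroups with three blocks, of sizes close to $n/4$, $n/2$, $n/4$. For arbitrary subgroups we find the exact maximum and the extremal groups for all but finitely many pairs $(n,q)$ with $n\geq 4$.
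\end{abstract}

\maketitle

\section{Introduction}

Let $q$ be a power of a prime $p$, and let $V$ be a vector space of dimension $n$ over $\FF_q$. For a finite group $G$ let $k(G)$ denote the number of its conjugacy classes, or equivalently of its irreducible complex characters.

A basic problem is to decide how large $k(G)$ can be for a subgroup $G$ of $GL(V)=GL_n(q)$. For completely reducible $G$, Liebeck and Pyber \cite{LP} proved that $k(G)\leq q^{10n}$, which confirmed a conjecture of Kov\'acs and Robinson \cite{KR}. For arbitrary subgroups even the leading term of $\log_q\max_G k(G)$ seems to have remained unknown. There are abelian subgroups of order $(q-1)q^{\lfloor n^2/4\rfloor}$, coming from Schur's commutative matrix algebras \cite{Sch}, so this term is at least $n^2/4$.

The available upper bounds pass through the unitriangular group $U$. The result of Liebeck and Pyber gives $k(G)\leq q^{10n}k(O_p(G))$, and $k(P)\leq (|U|\,k(U))^{1/2}$ for every $P\leq U$. Together with the estimate for $k(U)$ due to Vera-L\'opez and Arregi \cite{VA}, this yields $k(G)\leq q^{(1/3+o(1))n^2}$; compare \cite{LP}. Soffer's bound $k(U)\leq q^{(7/44+o(1))n^2}$ \cite{So} lowers $1/3$ to $29/88$. Since $k(U)\geq q^{(1/12+o(1))n^2}$ by Higman \cite{Hi} (see also \cite{Lim}), no estimate for $k(U)$ can take this argument below $7/24$.

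Here we close the gap.

\begin{theo}\label{main}
There is an absolute constant $c_0$ such that $k(G)\leq c_0\,q^{\lfloor n^2/4\rfloor+1}$ for every subgroup $G$ of $GL_n(q)$. If $G$ is a $p$-group, then $k(G)\leq \frac54\,q^{\lfloor n^2/4\rfloor}$.
\end{theo}

In view of this it is tempting to guess that Schur's abelian groups have the most classes. They do not. For instance, $GL_4(2)$ contains an extraspecial group of order $32$ with $17$ classes, whereas Schur's group has order $16$. Nevertheless the maximum can be found exactly, and we now describe the groups which attain it.

For subspaces $A\subseteq D\subseteq V$ let $R(A,D)$ be the group of all elements of $GL(V)$ that act trivially on $A$, $D/A$ and $V/D$. If these spaces have dimensions $a,b,c\geq0$, we call $R(A,D)$ a {\it radical of type} $(a,b,c)$. The type is {\it balanced} if $b=\lfloor n/2\rfloor$ and $|a-c|\leq1$. The balanced types are listed in Table~1.

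\begin{center}
Table 1

\medskip
\begin{tabular}{|c|c|c|}\hline
$n$ & $(a,b,c)$ & $\lfloor n^2/4\rfloor$\\ \hline
$4j$ & $(j,2j,j)$ & $4j^2$\\
$4j+1$ & $(j,2j,j+1)$, \ $(j+1,2j,j)$ & $2j(2j+1)$\\
$4j+2$ & $(j,2j+1,j+1)$, \ $(j+1,2j+1,j)$ & $(2j+1)^2$\\
$4j+3$ & $(j+1,2j+1,j+1)$ & $(2j+1)(2j+2)$\\ \hline
\end{tabular}
\end{center}

\medskip
For a balanced type $(a,b,c)$ put
$$\ka(n)=q^{\lfloor n^2/4\rfloor}\sum_{r=0}^{\min(a,c)}q^{-2br}\prod_{i=0}^{r-1}\frac{(q^a-q^i)(q^c-q^i)}{q^r-q^i}.$$
Thus $\ka(1)=1$, $\ka(2)=q$, $\ka(3)=q^2+q-1$, $\ka(4)=q^4+q-1$ and $\ka(5)=q^6+q^4-q^2$.

\begin{theo}\label{pgr}
Let $n\geq1$ and $q$ be arbitrary, and let $G$ be a $p$-subgroup of $GL_n(q)$. Then $k(G)\leq\ka(n)$. Equality holds if and only if $G$ is a radical of balanced type.
\end{theo}

For other subgroups one has to allow for the group $Z$ of scalar matrices.

\begin{theo}\label{all}
For all but finitely many pairs $(n,q)$ with $n\geq4$, every subgroup $G$ of $GL_n(q)$ has the following properties.

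$(1)$ $k(G)\leq(q-1)\ka(n)$, with equality if and only if $G=Z\times R$ for a radical $R$ of balanced type.

$(2)$ If $k(G)\geq 0.9\,|G\cap Z|\,q^{\lfloor n^2/4\rfloor}$, then $G=(G\cap Z)\times R$, where $R$ is a radical of type $(a,b,c)$ with $b\in\{\lfloor n/2\rfloor,\lceil n/2\rceil\}$.
\end{theo}

The condition $n\geq4$ is needed, as for $n=2,3$ a Singer subgroup has $q^n-1>(q-1)\ka(n)$ classes. We have not determined whether (1) fails for any pair with $n\geq4$. The proofs use neither the classification of finite simple groups nor computer calculations.

The plan is as follows. Let $G$ be a $p$-group, and let $N$ be the kernel of its action on an invariant hyperplane. To each non-trivial character of $N$ we attach a vector $v$ and a linear form $\vp$ with $\vp(v)\neq0$. Their common stabilizer acts faithfully in dimension $n-2$, and a refinement of Brauer's permutation lemma (Lemma~\ref{orb}) controls the sum of the indices of these stabilizers. The resulting induction is modelled on the classical proof of Mantel's theorem on triangle-free graphs, in which both ends of an edge are deleted. Restriction to a hyperplane is also the basis of Mirzakhani's proof \cite{Mi} of Schur's theorem. In Section~3 we examine the case where the inductive estimate is nearly attained, and in Section~4 we deduce Theorem~\ref{pgr}. In Section~5 we bound the contribution of elements whose semisimple part is not scalar. Theorems \ref{all} and \ref{main} are proved in Section~6.

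\medskip
{\it Notation.} Throughout, $m=\lfloor n/2\rfloor$ and $e(n)=\lfloor n^2/4\rfloor=m(n-m)$. Note that $e(n)-e(n-1)=m$ and $e(n)-e(n-2)=n-1$. We put $\delta(n)=\ka(n)/q^{e(n)}$. For a real number $z$ we write $z_+=\max(z,0)$. We fix a non-trivial character $\psi$ of the additive group of $\FF_q$.

If a group $H$ acts on a set, then $Hv$ and $H_v$ are the orbit and the stabilizer of a point $v$. If $H$ acts on an additive group $K$, then $C_K(H)$ is the group of fixed points, $[K,H]$ is the subgroup generated by all $hv-v$, and $[K,H,H]=[[K,H],H]$. The annihilator of a subspace $D$ in the dual space is $D^\perp$.

For a subspace $D$ of $V$, let $T(D)$ be the group of all elements of $GL(V)$ acting trivially on $D$ and on $V/D$. It is generated by transvections, and $R(A,D)=T(A)T(D)$.

\section{Preliminaries}

\subsection{Some properties of the function $\ka(n)$}

The class number of a radical is given by a standard computation, which we include.

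\begin{lemma}\label{rad}
Let $R$ be a radical of type $(a,b,c)$. Then
$$k(R)=q^{b(a+c)}\sum_M q^{-2b\rk M},$$
where $M$ runs over the $(c\times a)$-matrices over $\FF_q$. In particular, $k(R)=\ka(n)$ if the type is balanced. If $n\geq3$ and $b\geq m$, then $k(R)\leq\delta(n)q^{b(n-b)}\leq\ka(n)$, and $k(R)=\ka(n)$ only if the type is balanced.
\end{lemma}

Proof. An element of $R$ is given by blocks $B_1,B_2,B_3$ of sizes $a\times b$, $b\times c$, $a\times c$. Two elements commute if and only if $B_1B_2'=B_1'B_2$. So the number of commuting pairs is
$$q^{2ac}\cdot q^{-ac}\sum_M\Bigl|\sum_{B_1,B_2}\psi(\tr MB_1B_2)\Bigr|^2=q^{ac}\sum_M q^{2b(a+c-\rk M)}.$$
Division by $|R|=q^{ac+b(a+c)}$ gives the formula.

The number of matrices $M$ of rank $r\leq\min(a,c)$ is
$$|GL_r(q)|^{-1}\prod_{i=0}^{r-1}(q^a-q^i)(q^c-q^i).$$
It does not decrease when $a$ or $c$ grows. For fixed $a+c$, each factor of the product is largest exactly when $|a-c|\leq1$. So for $b\geq m$ the sum over $M$ is at most $\delta(n)$. For $n\geq3$, the contribution of $r=1$ shows that equality requires a balanced type. $\Box$

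\begin{lemma}\label{delta}
We have $1\leq\delta(n)\leq 5/4$, and $\delta(n)\to1$ as $q^n\to\infty$. Moreover, $\delta(n)<1.19$ if $q\geq3$ and $n\geq4$, and $\delta(n)<1.13$ if $q=2$ and $n\geq8$.
\end{lemma}

Proof. We have $\delta(1)=\delta(2)=1$ and $\delta(3)=1+(q-1)/q^2$. For $n\geq4$ put $z=q^{n-3m}$. Then $z\leq\min(q^{-1},q^{-n/5})$, and $z\leq q^{-3}$ for $n\geq8$. By the definition of $\ka(n)$,
$$\delta(n)\leq\sum_{r\geq0}\frac{z^r}{|GL_r(q)|}\leq 1+\frac z{q-1}+\frac{z^2}5.$$
This gives all the assertions, except for the bound $5/4$ when $q=2$ and $4\leq n\leq7$. For these see Table~2 in the Appendix. $\Box$

\medskip
For $n\geq3$ we shall use the quantities
\begin{equation}\label{not}
f=\ka(n-2),\qquad X=q^{n-1}f,\qquad y=\frac{\ka(n-1)}X,\qquad \theta=\frac23+\frac1{3q}.
\end{equation}
Observe that $X=\delta(n-2)q^{e(n)}$ and $y=q^{-m}\delta(n-1)/\delta(n-2)\leq\frac54q^{-m}$. Put also
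$$y_0=\min\bigl(y,\tfrac14\bigr),\qquad \beta=\max\bigl(\tfrac34+\tfrac32y_0,\ \theta+q^{-m}\bigr),\qquad \tau(n)=\beta X-f.$$

\begin{lemma}\label{tau}
Let $n\geq4$.

$(1)$ $\tau(n)<\ka(n)$ unless $(n,q)=(5,2)$.

$(2)$ $\tau(n)<0.85\,q^{e(n)}$ if $q^n$ is large enough.
\end{lemma}

Proof. (1) We have $\ka(n)/X=\delta(n)/\delta(n-2)$. Lemma~\ref{delta} and the values of $\delta(2),\delta(3),\delta(4)$ give the following estimates.

\begin{center}
\begin{tabular}{|l|c|c|c|}\hline
range & $\ka(n)/X$ & $y$ & $\beta$\\ \hline
$q=2$, $n\geq10$ & $>0.88$ & $<0.036$ & $<0.87$\\
$q\geq3$, $n\geq6$ & $>0.84$ & $<0.045$ & $<0.82$\\
$q\geq5$, $n=5$ & $>0.86$ & $<0.04$ & $<0.81$\\
$q\geq3$, $n=4$ & $>1$ & $<0.14$ & $<0.96$\\ \hline
\end{tabular}
\end{center}

\noindent The remaining eight pairs $(n,q)$ are listed in Table~2.

(2) As $q^n\to\infty$, we have $\delta(n-2)\to1$, $q^{-m}\to0$ and $y\to0$, while $\theta\leq5/6$. $\Box$

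\subsection{Class numbers and orbits}

The following facts are well known; see Gallagher \cite{Ga}.

\begin{lemma}\label{gal}
Let $H$ be a finite group, $N$ a normal subgroup and $J$ a subgroup.

$(1)$ $k(H)\leq k(N)k(H/N)$.

$(2)$ $k(H)\leq\sum_\lam k(H_\lam/N)$, where $\lam$ runs over representatives of the $H$-orbits of irreducible characters of $N$.

$(3)$ $k(H)\leq\sum_g|C_H(g):C_J(g)|\leq|H:J|\,k(J)$, where $g$ runs over representatives of the classes of $J$.
\end{lemma}

The first inequality in (3) comes from
$$|H|\,k(H)=\sum_{h\in H}|C_H(h)|\leq|H:J|\sum_{h\in H}|C_J(h)|=|H:J|\sum_{g\in J}|C_H(g)|.$$
We need a case in which (3) can be improved by a constant factor.

\begin{lemma}\label{aff}
Let a finite $p$-group $H$ act transitively by affine maps on an affine space $\Omega$ over $\FF_q$. Let $J$ be a point stabilizer, and suppose that each subgroup of $J$ has at most $f$ classes. If $J$ acts non-trivially on $\Omega$, then $k(H)\leq\theta\,|\Omega|\,f$.
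\end{lemma}

Proof. Choose a subgroup $J_0$ of index $p$ in $J$ that contains the kernel of the action. Let $k_0$ and $k_1$ be the numbers of classes of $J$ inside and outside $J_0$. For $g\in J$, the index $|C_H(g):C_J(g)|$ is at most the number of fixed points of $g$ on $\Omega$. If $g\notin J_0$, these points form a proper affine subspace. So Lemma~\ref{gal}(3) gives $k(H)\leq|\Omega|(k_0+k_1/q)$.

There are $|J|k_0$ commuting pairs in $J\times J_0$. Of these, $|J_0|k(J_0)$ have their first entry in $J_0$, and $|J|k_1/p$ do not. Hence $pk_0=k(J_0)+k_1$, and so $2k_0-k_1\leq f$. Also $k_0+k_1\leq f$. Therefore
$$k_0+\frac{k_1}q=\frac{q+2}{3q}(k_0+k_1)+\frac{q-1}{3q}(2k_0-k_1)\leq\theta f.\qquad\Box$$

By Brauer's permutation lemma \cite[6.32, 6.33]{Is}, a finite group acting on a finite abelian group has equally many orbits on the elements and on the characters. The next lemma is a weighted version of this.

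\begin{lemma}\label{orb}
Let a finite group $H$ act on a finite abelian group $K$. For a character $\lam\neq1$ of $K$ put
$$\mu(\lam)=\min\{|Hv| : v\in K,\ \lam(v)\neq1\}.$$
Then, for every real $h\geq0$,
$$\sum_\lam\min(\mu(\lam),h)\leq\sum_{O}\min(|O|,h),$$
where $\lam$ runs over representatives of the orbits of non-trivial characters, and $O$ runs over the orbits on $K\setminus\{0\}$. In particular, $\sum_\lam\mu(\lam)\leq|K|-1$.
\end{lemma}

Proof. For real $s\geq0$ let $K(s)$ be the subgroup generated by all orbits of size at most $s$. A character $\lam\neq1$ satisfies $\mu(\lam)>s$ if and only if it is trivial on $K(s)$. By Brauer's lemma, the number of orbits of such characters equals the number of non-zero orbits on $K/K(s)$. This is at most the number of orbits on $K\setminus K(s)$, and hence at most the number of $O$ with $|O|>s$. Now integrate over $0\leq s\leq h$. $\Box$

\section{Restriction to a hyperplane}

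In this section $n\geq3$, and we assume that Theorem~\ref{pgr} holds in all dimensions less than $n$. We use the notation \eqref{not}.

Let $G$ be a $p$-subgroup of $GL(V)$ and $W$ a $G$-invariant hyperplane. Then $G$ acts trivially on $V/W$. Let $N$ be the kernel of the action on $W$, and let $L=G/N\leq GL(W)$. Choose $u\in V\setminus W$ and put
$$K=K_W=\{gu-u: g\in N\}.$$
This is an additive subgroup of $W$, and $g\mapsto gu-u$ is a $G$-equivariant isomorphism $N\to K$. If $K$ is an $\FF_q$-subspace, it does not depend on $u$. Put $d=|W:K|$, so that $X=df|K|$. We use $\mu(\lam)$ and $K(s)$ as in Lemma~\ref{orb} and its proof, for the action of $L$ on $K$.

Every character of the additive group $W$ equals $\psi\circ\vp$ for a unique $\vp\in W^*$. For a character $\lam$ of $K$, let $\Phi_\lam$ be the set of those $\vp$ for which $\psi\circ\vp$ extends $\lam$. It is a coset of $\Phi_1$, and $|\Phi_\lam|=d$.

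By Lemma~\ref{gal}(2),
\begin{equation}\label{cliff}
k(G)\leq k(L)+\sum_\lam k(L_\lam).
\end{equation}
Here and below, sums over $\lam$ run over representatives of the $L$-orbits of non-trivial characters of $K$.

\subsection{Upper bounds}

\begin{lemma}\label{basic}
Let $v\in K$ with $\lam(v)\neq1$, and let $\vp\in\Phi_\lam$. Then the stabilizer $L_{v,\vp}$ of the pair $(v,\vp)$ lies in $L_\lam$ and embeds in $GL_{n-2}(q)$. We have
\begin{equation}\label{index}
k(L_\lam)\leq f\,|L_\lam:L_{v,\vp}|\leq df\,|L_\lam v|.
\end{equation}
In particular, $k(L_\lam)\leq df\mu(\lam)$, and
\begin{equation}\label{rec}
k(G)\leq k(L)+(q^{n-1}-d)f.
\end{equation}
\end{lemma}

Proof. An element that fixes $\vp$ fixes $\lam$. As $\vp(v)\neq0$, we have $W=\FF_qv\oplus\ker\vp$, so $L_{v,\vp}$ acts faithfully on $\ker\vp$. Thus $k(L_{v,\vp})\leq f$. The $L_\lam$-orbit of $(v,\vp)$ lies in $L_\lam v\times\Phi_\lam$, so \eqref{index} follows from Lemma~\ref{gal}(3). Finally, \eqref{rec} follows from \eqref{cliff} and Lemma~\ref{orb}. $\Box$

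\medskip
Suppose now that $K\neq0$, and put
$$A=[K,L],\qquad I=|K:A|,\qquad x=\frac{I\,k(L)}X=\frac{k(L)}{df|A|},\qquad t=\max_{\lam\neq1}\mu(\lam).$$
Since $L$ is a $p$-group, $I\geq2$. The $L$-invariant characters of $K$ are the $I$ characters of $K/A$. Applying \eqref{index} to these, we obtain
\begin{equation}\label{inv}
k(L)\leq df\,|Lv|\ \text{ for all }v\in K\setminus A,\qquad\text{and}\qquad k(L)\leq dft.
\end{equation}
We shall repeatedly use that $d$, $I$, $|A|$ and all orbit sizes are powers of $p$.

\begin{lemma}\label{half}
Suppose that $K\neq0$. Then
\begin{equation}\label{e1}
k(G)+df\leq k(L)+\tfrac34X+(I-1)\bigl(k(L)-\tfrac12dft\bigr)_+.
\end{equation}
If $k(L)>\frac12dft$, then also
\begin{equation}\label{e2}
k(G)+df\leq\tfrac12(1+x)(1+I^{-1})X.
\end{equation}
\end{lemma}

Proof. By the choice of $t$ we have $K(t)=K$, whereas $K_0:=K(t/2)$ is a proper subgroup.

Suppose that $\lam$ is not $L$-invariant. As $K=K(t)$, there is an orbit $O$ of size at most $t$ on which $\lam$ is not constant. Choose $v\in O$ with $\lam(v)\neq1$. Since $\lam$ is constant on $L_\lam v$, we have $L_\lam v\neq O$, and so $|L_\lam v|\leq t/2$. Lemma~\ref{basic} now gives
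$$k(L_\lam)\leq df\min(\mu(\lam),t/2).$$
For each of the $I-1$ invariant characters $\lam\neq1$ we have $k(L)\leq df\mu(\lam)$, whence
$$k(L_\lam)=k(L)\leq df\min(\mu(\lam),t/2)+\bigl(k(L)-\tfrac12dft\bigr)_+.$$
Every orbit outside $K_0$ has size at least $t$. So Lemma~\ref{orb} yields
$$\sum_\lam\min(\mu(\lam),t/2)\leq|K_0|-1+\tfrac12(|K|-|K_0|).$$
Substituting in \eqref{cliff}, we get
$$k(G)+df\leq k(L)+\tfrac12\bigl(1+|K:K_0|^{-1}\bigr)X+(I-1)\bigl(k(L)-\tfrac12dft\bigr)_+.$$
This implies \eqref{e1}.

If $k(L)>\frac12dft$, then \eqref{inv} shows that $K_0\subseteq A$ and that $k(L)-\frac12dft\leq\frac12k(L)$. So the right hand side is at most $\frac12(I+1)k(L)+\frac12(1+I^{-1})X$, which is \eqref{e2}. $\Box$

\begin{lemma}\label{trans}
Suppose that $K\neq0$ and $x>1/2$. Then $K$ and $A$ are $\FF_q$-subspaces. If $v\in K$ and $\vp\in A^\perp\subseteq W^*$ satisfy $\vp(v)\neq0$, then $L$ is transitive on
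$$\Omega(v,\vp)=(v+A)\times(\vp+K^\perp).$$
Furthermore,
\begin{equation}\label{e3}
k(G)+df\leq(x+I^{-1})X.
\end{equation}
\end{lemma}

Proof. Let $v\in K\setminus A$, let $\lam$ be any invariant character with $\lam(v)\neq1$, and let $\vp\in\Phi_\lam$. The set $(v+A)\times\Phi_\lam$ is $L$-invariant and has size $d|A|$. By \eqref{index}, the orbit of $(v,\vp)$ has size at least $k(L)/f=xd|A|>\frac12d|A|$. So this orbit is the whole set.

The value of a form at a vector is constant on an orbit of pairs. Hence $\chi(v)=0$ for all $\chi\in\Phi_1$. As $K\setminus A$ generates $K$, the forms in $\Phi_1$ vanish on the $\FF_q$-span of $K$. Since $|\Phi_1|=|W:K|$, this span is $K$, and $\Phi_1=K^\perp$. Then $A=[K,L]$ is a subspace as well. For a pair $(v,\vp)$ as in the statement, we can multiply $\vp$ by a scalar so that $\psi(\vp(v))\neq1$. The transitivity then follows from the first paragraph.

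We have also shown that $Lv=v+A$ for all $v\in K\setminus A$. So $\mu(\lam)=|A|$ for every invariant $\lam\neq1$. By Lemma~\ref{orb}, the sum of $\mu(\lam)$ over the non-invariant orbit representatives is at most $|K|-1-(I-1)|A|=|A|-1$. Hence $k(G)\leq I\,k(L)+df(|A|-1)$, which is \eqref{e3}. $\Box$

\subsection{Groups with many classes}

We say that $W$ is {\it good} for $G$ if $K=K_W$ is an $\FF_q$-subspace and
\begin{enumerate}
\item[(G1)] $\dim K/[K,G]\geq m$;
\item[(G2)] $[K,G,G]=0$;
\item[(G3)] $K=W$ or $K=[W,G]$.
\end{enumerate}

\begin{lemma}\label{crit}
Suppose that $K\neq0$, $x>1/2$ and $I\geq q^m$. If $x>\theta$, or if $L$ is abelian, then $W$ is good.
\end{lemma}

Proof. Lemma~\ref{trans} applies, and (G1) holds. Let $(v,\vp)$ be as in that lemma. We claim that $L_{v,\vp}$ acts trivially on $\Omega(v,\vp)$. If $L$ is abelian, this follows from transitivity. If $x>\theta$, it follows from Lemma~\ref{aff}, because $k(L)=x|\Omega(v,\vp)|f$ and $L_{v,\vp}$ embeds in $GL_{n-2}(q)$. Thus $L_{v,\vp}$ acts trivially on $A$ and on $K^\perp$.

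Let $b=\dim K/A\geq m$. Then $\dim A+\dim K^\perp=n-1-b\leq b$. Suppose that some $g\in L$ acts non-trivially on $A$ or on $K^\perp$. Then
$$\dim C_A(g)+\dim C_{K^\perp}(g)<b.$$
As $g-1$ maps $K$ into $A$ and $A^\perp$ into $K^\perp$, both $C_K(g)$ and $C_{A^\perp}(g)$ have dimension at least $b$. So the dimensions of their images in $K/A$ and in $A^\perp/K^\perp=(K/A)^*$ add up to more than $b$. These images cannot annihilate each other. Hence $g\in L_{v,\vp}$ for some $v\in K$ and $\vp\in A^\perp$ with $\vp(v)\neq0$, a contradiction.

Therefore $[A,L]=0$, which is (G2), and $A\subseteq[W,L]\subseteq K$. If $[W,L]\neq K$, choose $\vp\in W^*$ that vanishes on $[W,L]$ but not on $K$. Then $L$ fixes $\vp$ and is transitive on $\vp+K^\perp$, so $K=W$. This proves (G3). $\Box$

\begin{propo}\label{good}
If $n\geq4$ and $k(G)>\tau(n)$, then $W$ is good.
\end{propo}

Proof. We have $k(G)+df>\beta X$, $y\leq5/16$ and $f\leq X/8$. If $K=0$, then $k(G)=k(L)\leq yX<\tau(n)$. So $K\neq0$. As $y\leq\frac32y_0$, it follows from \eqref{e1} that $k(L)>\frac12dft$. So \eqref{e2} holds. Note that $x/I=k(L)/X\leq y$.

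Suppose that $x\leq1/2$. Then $x/I\leq y_0$ and $(\frac12-x)(\frac12-I^{-1})\geq0$. Hence
$$\tfrac12(1+x)(1+I^{-1})\leq\tfrac34+\tfrac32\,x/I\leq\beta,$$
contrary to \eqref{e2}. So $x>1/2$. By Lemma~\ref{trans}, $I$ is a power of $q$ and $x+I^{-1}>\beta$.

Suppose that $I<q^m$. Then $x\leq Iy\leq 5/(4q)\leq5/8$. Also $I^{-1}\leq\min(y/x,1/2)\leq2y_0$. So $x+I^{-1}\leq\frac58+2y_0\leq\frac34+\frac32y_0\leq\beta$, a contradiction.

Thus $I\geq q^m$, and $x>\beta-q^{-m}\geq\theta$. Now Lemma~\ref{crit} applies. $\Box$

\medskip
The pair excluded in Lemma~\ref{tau}(1) needs a separate argument.

\begin{lemma}\label{52}
If $(n,q)=(5,2)$ and $k(G)\geq\ka(5)=76$, then $W$ is good.
\end{lemma}

Proof. Here $f=5$, $X=80$, $\theta=5/6$ and $k(L)\leq17$. In particular, $K\neq0$. We first observe:

\smallskip
$(*)$ If $k(L)\geq16$, then either $L$ is abelian of order $16$, or $[W,L]$ is a hyperplane of $W$ and $L$ is transitive on $W\setminus[W,L]$.
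\smallskip

\noindent This is clear if $|L|\leq16$, and also if $|L|=64$, when $L$ is a Sylow subgroup of $GL_4(2)$. If $|L|=32$, then $k(L)\equiv32\pmod3$, as the square of each character degree is $1$ modulo $3$. So $k(L)=17$, and $L$ is a radical of type $(1,2,1)$ by Theorem~\ref{pgr} in dimension $4$. This proves $(*)$.

By \eqref{e1},
$$76+5d\leq k(L)+60+(I-1)\bigl(k(L)-\tfrac52dt\bigr)_+.$$
So the last term is positive. Thus $\frac52dt<k(L)\leq5dt$, and $dt\leq4$.

Suppose that $I=2$. If $dt\leq2$, the right hand side is at most $75$. So $dt=4$ and $26+5d\leq2k(L)$. This forces $d=1$, $t=4$ and $k(L)\geq16$. Then $A=[W,L]$ is a hyperplane of $W$, and some $v\in W\setminus A$ has $|Lv|\leq4$. By $(*)$, $L$ is abelian of order $16$. But $A$ is the only maximal $L$-submodule of $W$, so $Lv$ spans $W$. Hence $L_v=1$ and $|Lv|=16$, a contradiction.

So $I\geq4=q^m$, and \eqref{e2} gives $x>1/2$. By Lemma~\ref{crit} we may assume that $x\leq5/6$. Then \eqref{e3} forces $I=4$. Now $k(L)=20x<17$, and \eqref{e3} reads $76+5d\leq4k(L)+20$. So $k(L)=16$ and $d=1$. As $[W,L]$ has codimension $2$ in $W$, the group $L$ is abelian by $(*)$, and Lemma~\ref{crit} applies again. $\Box$

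\section{Proof of Theorem \ref{pgr}}

We first show that radicals can be recognized from their invariant hyperplanes.

\begin{propo}\label{recog}
Let $n\geq4$ and let $G$ be a $p$-subgroup of $GL(V)$. Suppose that all $G$-invariant hyperplanes of $V$ and of $V^*$ are good. Then $G$ is a radical of type $(a,b,c)$ with $b\geq m$.
\end{propo}

Proof. Put $C=C_V(G)$ and $D=[V,G]$. Then $C_{V^*}(G)=D^\perp$ and $[V^*,G]=C^\perp$. The invariant hyperplanes of $V$ are those containing $D$. Consider the statement
\begin{equation}\label{full}
K_W=D\ \text{ for every hyperplane }W\supseteq D.
\end{equation}
It implies that $T(D)\leq G$, since $T(D)$ is generated by transvections.

(i) {\it If $\dim V/D\geq2$, then \eqref{full} holds.} Let $W\neq W'$ be hyperplanes containing $D$. We can compute $K_{W'}$ using a vector $u\in W\setminus W'$. Together with (G3) this gives $K_{W'}\subseteq[W,G]\subseteq K_W$. By symmetry, $K_W=K_{W'}$. Hence $D=[W,G]+[W',G]\subseteq K_W\subseteq D$.

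(ii) {\it If $\dim V/D=\dim C=1$, then \eqref{full} holds.} Here $W=D$; write $K=K_W$. By (G2), $[K,G]\subseteq C$. Also $[K,G]\neq0$, because $\dim K\geq m>\dim C$. So $\dim K\geq m+1$ by (G1). In the same way, the subspace $K'$ attached to the hyperplane $C^\perp$ of $V^*$ satisfies $[K',G]\subseteq D^\perp$ and $\dim K'\geq m+1$. The inclusion means that $K'$ annihilates $[D,G]$. So $\dim[W,G]\leq n-m-1\leq m<\dim K$, and (G3) gives $K=W$.

The hypothesis and the conclusion are unchanged when $V$ is replaced by $V^*$. By (i) and (ii) we may therefore assume \eqref{full}. Then $D\neq0$ and $T(D)\leq G$, so $C\subseteq D$. By (G2), $[D,G]\subseteq C$. Hence $G\leq R(C,D)=T(D)T(C)$, and
$$G=T(D)\,(G\cap T(C)).$$

We claim that $T(C)\leq G$. If $\dim C\geq2$, this follows from (i) applied to $V^*$. Let $C=\FF_qw$. Then $G\cap T(C)$ consists of the maps $v\mapsto v+\vp(v)w$ with $\vp\in K'$, where $K'$ is again the subspace attached to $C^\perp$. As $T(D)\leq G$, we have $D^\perp\subseteq K'$. So the common kernel of the forms in $K'$ lies in $D$, and it is fixed by both factors of $G$. It therefore equals $C$. Thus $K'=C^\perp$, which proves the claim.

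So $G=R(C,D)$. If $C\neq D$, then $[D,G]=C$, and $\dim D/C\geq m$ by (G1). If $C=D$, then $G=T(D)=R(0,D)$, and $\dim D\geq m$ by (G1). $\Box$

\medskip
{\it Proof of Theorem} \ref{pgr}. By Lemma~\ref{rad}, radicals of balanced type have $\ka(n)$ classes. We show by induction on $n$ that every $p$-subgroup $G$ with $k(G)\geq\ka(n)$ is such a radical. This is obvious for $n\leq2$. For $n=3$, \eqref{rec} gives $k(G)\leq k(L)+q^2-d$, where $|L|\leq q$. So $|L|=q$ and $d=1$. Hence $|G|=q^3$, and $G$ is a radical of type $(1,1,1)$.

Let $n\geq4$. By Lemma~\ref{tau}(1), Proposition~\ref{good} and Lemma~\ref{52}, every invariant hyperplane of $V$ is good. The same applies to $V^*$. By Proposition~\ref{recog}, $G$ is a radical with $b\geq m$, and its type is balanced by Lemma~\ref{rad}. $\Box$

\begin{propo}\label{stab}
Let $n\geq4$ and let $q^n$ be large enough. If $G$ is a $p$-subgroup of $GL_n(q)$ with $k(G)\geq0.85\,q^{e(n)}$, then $G$ is a radical of type $(a,b,c)$ with $b\in\{m,n-m\}$.
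\end{propo}

Proof. By Lemma~\ref{tau}(2) and Propositions \ref{good} and \ref{recog}, $G$ is a radical with $b\geq m$. If $b>n-m$, then Lemmas \ref{rad} and \ref{delta} give $k(G)\leq\frac54q^{e(n)-1}$, a contradiction. $\Box$

\section{Semisimple elements}

In this section $G$ is an arbitrary subgroup of $GL_n(q)$. Eigenvalues and eigenspaces are taken over the algebraic closure of $\FF_q$. For a semisimple element $s$, let $\nu(s)$ be the codimension of its largest eigenspace.

\begin{lemma}\label{split}
Let $s\in GL_n(q)$ be semisimple, with $\nu(s)=r$. The elements of $G$ that are conjugate to $s$ in $GL_n(q)$ form at most $n^{12r\log_2n}$ classes of $G$.
\end{lemma}

Proof. Write $s=s_1\cdots s_h$, where the $s_j$ are the $\ell_j$-parts of $s$ for distinct primes $\ell_j$. Put $u_j=s_1\cdots s_j$ and $u_0=1$. For each eigenspace $E$ of $u_{j-1}$ choose an eigenvalue $\zeta_E$ of $s_j$ on $E$ of largest multiplicity. Let $r_j$ be the sum, over all $E$, of the codimension in $E$ of the $\zeta_E$-eigenspace of $s_j$.

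We first show that $\sum_jr_j\leq2r\log_2n$. Fix a basis of eigenvectors of $s$. If a basis vector contributes to $r_j$, then the eigenspace of $u_j$ containing it has at most half the dimension of the eigenspace of $u_{j-1}$ containing it. So each basis vector contributes at most $\log_2n$ times. This suffices if $r\geq n/2$. If $r<n/2$, the $n-r$ basis vectors in the largest eigenspace of $s$ never contribute, and the inequality follows again.

Now fix $j$ and an element $u\in G$ conjugate to $u_{j-1}$ in $GL_n(q)$. Let $\mathcal Y$ be the set of $\ell_j$-elements $g\in C_G(u)$ such that $ug$ is conjugate to $u_j$ in $GL_n(q)$. By induction on $j$, it is enough to prove that $\mathcal Y$ consists of at most $n^{6r_j}$ classes of $C_G(u)$. Replacing $s$ by a conjugate, we may assume that $u=u_{j-1}$. Then each $g\in\mathcal Y$ has the same eigenvalues as $s_j$, with multiplicities, on every eigenspace $E$ of $u$.

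Let $\Lambda$ be a Sylow $\ell_j$-subgroup of $C_G(u)$. Every class in $\mathcal Y$ meets $\Lambda$. As $\ell_j\neq p$, the group $\Lambda$ is monomial on each $E$ in a suitable basis. Let $v_1,\ldots,v_n$ be the union of these bases, and put $\zeta_i=\zeta_E$ for $v_i\in E$.

Let $g\in\mathcal Y\cap\Lambda$, and let $\pi$ be the permutation of $\{1,\ldots,n\}$ induced by $g$. On the span of a cycle of length $l$, the element $g$ has $l$ distinct eigenvalues. So a cycle consisting of indices $i$ with $gv_i\neq\zeta_iv_i$ contributes at least $\max(1,l-1)\geq l/2$ to $r_j$. Hence all such indices lie in a set $J$ of size $w=\min(2r_j,n)$, and $\pi$ fixes each index outside $J$. There are at most $n^w$ choices for $(J,\pi)$. On the span of a cycle of length $l$ in $J$, the element $g^l$ acts as a scalar, which is the $l$-th power of an eigenvalue of $s_j$. There are at most $n^w$ choices for these scalars.

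Fix $J$, $\pi$, the scalars, and one element $g$ with these data. Every other such element lies in $g\Delta$, where $\Delta$ is the group of diagonal elements of $\Lambda$ whose entries are $1$ outside $J$ and have product $1$ along each cycle of $\pi$. The group $\Delta$ is abelian, is normalized by $g$, and has at most $w$ generators. It has $|\Delta:[\Delta,g]|$ orbits on $g\Delta$ under conjugation.

Let $l$ be the order of $\pi$. It is a prime power, so $l\leq n$. For $z\in\Delta$ we have $zz^g\cdots z^{g^{l-1}}=1$, and therefore $z^l\in[\Delta,g]$. So $|\Delta:[\Delta,g]|\leq n^w$. Altogether there are at most $n^{3w}\leq n^{6r_j}$ classes. $\Box$

\medskip
For a semisimple element $s\in G$ let $P_s$ be a Sylow $p$-subgroup of $C_G(s)$. Put
$$\Sigma(G)=\sum_s k(P_s),$$
where $s$ runs over representatives of the $G$-classes of non-scalar semisimple elements.

\begin{lemma}\label{err}
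$(1)$ There is a constant $c_n$, depending only on $n$, such that $k(P_s)\leq c_nq^{e(n)-1}$ for every non-scalar $s$, and $\Sigma(G)\leq c_nq^{e(n)+1}$. If $n\geq4$, then $\Sigma(G)\leq c_nq^{e(n)}$.

$(2)$ If $n\geq2^{14}$, then $\Sigma(G)\leq q^{e(n)-n/11}$.
\end{lemma}

Proof. Let $\nu(s)=r\geq1$. The centralizer of $s$ in $GL_n(q)$ is $\prod_{i=1}^hGL_{n_i}(q^{d_i})$, where $\sum d_in_i=n$, $\sum d_i\geq2$, $\max n_i=n-r$ and $h\leq r+1$. By Lemma~\ref{gal}(1), Theorem~\ref{pgr} and Lemma~\ref{delta},
\begin{equation}\label{cent}
k(P_s)\leq(5/4)^{r+1}q^{\sum d_ie(n_i)}.
\end{equation}

(1) For positive integers $i,j$ we have $e(i+j)-e(i)-e(j)=\lceil ij/2\rceil$. This is at least $1$, and at least $2$ if $i+j\geq4$. Hence
$$\sum d_i(e(n_i)+1)\leq e(n)+1,$$
with strict inequality for $n\geq4$. As $\sum d_i\geq2$, the bound for $k(P_s)$ follows. A given list of pairs $(n_i,d_i)$ occurs for at most $q^{\sum d_i}$ semisimple classes of $GL_n(q)$. The number of lists is bounded in terms of $n$, and by Lemma~\ref{split} so is the number of $G$-classes in each semisimple class. This gives the bounds for $\Sigma(G)$.

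(2) At most $q^{2r}$ semisimple classes of $GL_n(q)$ have $\nu=r$. Indeed, there are at most $q^n$ characteristic polynomials in all. If $r<n/2$, the eigenvalue of multiplicity $n-r$ lies in $\FF_q$, and there are at most $q^{r+1}$ of them. Next, $\sum d_ie(n_i)\leq n(n-r)/4$ and $(5/4)^{r+1}\leq q^r$. So \eqref{cent} and Lemma~\ref{split} give
$$\Sigma(G)\leq\sum_{r\geq1}q^{\,n^2/4-r(n/4-3-12(\log_2n)^2)}.$$
For $n\geq2^{14}$ we have $n/4-3-12(\log_2n)^2\geq n/10$. Hence $\Sigma(G)\leq2q^{n^2/4-n/10}\leq q^{e(n)-n/11}$. $\Box$

\section{Proof of the main results for arbitrary subgroups}

\begin{lemma}\label{normal}
Let $G\leq GL(V)$, and suppose that a Sylow $p$-subgroup $S=R(A,D)$ of $G$ is a radical of type $(a,b,c)$ with $b\geq2$. Then $S$ is normal in $G$.
\end{lemma}

Proof. Let $g\in G$ be a transvection, and suppose that $D'=gD\neq D$. Then $\dim(D\cap D')=a+b-1>a$, and $G$ contains $T(D)$ and $T(D')$. Let $Y$ be the group of all $h\in T(D')$ with $(h-1)V\subseteq D\cap D'$. It stabilizes $D$, so $Q=T(D)Y$ is a $p$-subgroup of $G$. We have $[V,Q]\supseteq D$ and $[D,Y]=D\cap D'$. Thus $\dim[V,Q,Q]>a$. This is impossible, because $Q$ is conjugate to a subgroup of $S$ and $[V,S,S]\subseteq A$.

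So every transvection in $G$ stabilizes $D$. The same argument in $V^*$ shows that it stabilizes $A$, and hence it normalizes $S$. Every conjugate of $S$ in $G$ is generated by transvections. It therefore normalizes $S$, and so equals $S$. $\Box$

\medskip
Let $k_p(G)$ be the number of classes of $p$-elements of $G$, including the identity. It is at most the class number of a Sylow $p$-subgroup. By the Jordan decomposition, $k(G)=\sum_sk_p(C_G(s))$, where $s$ runs over representatives of the semisimple classes of $G$. Hence
\begin{equation}\label{jordan}
k(G)\leq|G\cap Z|\,k_p(G)+\Sigma(G).
\end{equation}

{\it Proof of Theorem} \ref{all}. Statement (1) follows from (2) and Theorem~\ref{pgr}, so we prove (2). We have $k(GZ)=|Z:G\cap Z|\,k(G)$, and $G$ contains a Sylow $p$-subgroup of $GZ$. So we may assume that $Z\leq G$.

Below, $o(1)$ refers to $q^n\to\infty$ with $n\geq4$, uniformly in $G$. Apply Lemma~\ref{err}(1) for bounded $n$ and Lemma~\ref{err}(2) for large $n$. This gives
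$$\Sigma(G)=o(1)(q-1)q^{e(n)},\qquad k(P_s)=o(1)q^{e(n)}\ \text{ for non-scalar }s.$$
Let $S$ be a Sylow $p$-subgroup of $G$. By \eqref{jordan} and the hypothesis,
\begin{equation}\label{low}
k(S)\geq k_p(G)\geq(0.9-o(1))q^{e(n)}.
\end{equation}
So for $q^n$ large enough, Proposition~\ref{stab} shows that $S$ is a radical with $b\in\{m,n-m\}$. By Lemma~\ref{normal}, $S$ is normal in $G$. In particular, $k_p(G)$ is the number of $G$-orbits on the classes of $S$.

Suppose that $G\neq Z\times S$. Then $G$ contains a non-scalar semisimple element $s$, and $P_s=C_S(s)$. As $s$ acts coprimely on $S$, every $s$-invariant class of $S$ meets $C_S(s)$, by Glauberman's lemma \cite[13.8]{Is}. So $s$ fixes at most $k(P_s)$ classes of $S$. By Theorem~\ref{pgr} and Lemma~\ref{delta},
$$k_p(G)\leq\tfrac12\bigl(k(S)+k(P_s)\bigr)\leq\bigl(\tfrac58+o(1)\bigr)q^{e(n)}.$$
For large $q^n$ this contradicts \eqref{low}. $\Box$

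\medskip
{\it Proof of Theorem} \ref{main}. The statement on $p$-groups follows from Theorem~\ref{pgr} and Lemma~\ref{delta}. Together with \eqref{jordan} it gives $k(G)\leq\frac54(q-1)q^{e(n)}+\Sigma(G)$ for every $G$. By Lemma~\ref{err}, $\Sigma(G)/q^{e(n)+1}$ is bounded by an absolute constant. $\Box$

\section{Appendix: Numerical data}

Table~2 contains the values used in Lemmas \ref{delta} and \ref{tau}. For $q=2$ the formula for $\ka(n)$ gives
\begin{align*}
\ka(6)&=2^9+3\cdot2^3, & \ka(7)&=2^{12}+9\cdot2^6+6,\\
\ka(8)&=2^{16}+9\cdot2^8+6, & \ka(9)&=2^{20}+21\cdot2^{12}+42\cdot2^4.
\end{align*}

\begin{center}
Table 2: $\tau(n)$ and $\ka(n)$ for small $n$ and $q$

\medskip
\begin{tabular}{|c|r|r|r|r|r|}\hline
$(n,q)$ & $\ka(n-2)$ & $\ka(n-1)$ & $X$ & $\lfloor\tau(n)\rfloor$ & $\ka(n)$\\ \hline
$(4,2)$ & 2 & 5 & 16 & 16 & 17\\
$(5,2)$ & 5 & 17 & 80 & 81 & 76\\
$(6,2)$ & 17 & 76 & 544 & 505 & 536\\
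$(7,2)$ & 76 & 536 & 4864 & 4585 & 4678\\
$(8,2)$ & 536 & 4678 & 68608 & 60925 & 67846\\
$(9,2)$ & 4678 & 67846 & 1197568 & 1068143 & 1135264\\
$(5,3)$ & 11 & 83 & 891 & 781 & 801\\
$(5,4)$ & 19 & 259 & 4864 & 4017 & 4336\\ \hline
\end{tabular}
\end{center}

\end{document}
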